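\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{facts}[theorem]{\indent\sc Facts}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}
\newtheorem{notation}[theorem]{\indent\sc Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\text{\rm\pounds}}
\newcommand{\Int}{{\rm Int}}
\newcommand{\ord}{{\rm ord}}

\title{How many finite polylogarithms can vanish at an algebraic point?}
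\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a prime $p$ and an integer $k\ge1$, let $\fl_{k,p}(z)=\sum_{0<j<p}z^j/j^k$ be the finite polylogarithm of weight $k$. Let $\alpha\neq0,1$ belong to a number field $K$. The residues of $\fl_{k,p}(\alpha)$, for varying $p$, form an element $\fl_k(\alpha)$ of the ring of integers modulo infinitely large primes. We prove that, for large $s$, the elements $1,\fl_1(\alpha),\ldots,\fl_s(\alpha)$ span a $K$-vector space of dimension $\gg\sqrt{s/\log s}$, and that $\gg s^{2/3}/(\log s)^{1/3}$ of them lie outside $K$. There is no condition on the height or the degree of $\alpha$. The results hold on every set of primes of positive density, and for linear combinations of values at distinct points. They are also uniform in the height. For instance, for every integer $a\ge2$ and for at least half of the primes $p$, one of the first $O(\sqrt{\log a})$ sums $\fl_{k,p}(a)$ is non-zero modulo $p$.
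\end{abstract}
\textit{Key words}:~finite polylogarithms, linear independence, irrationality, Fermat quotients, Euler numbers, Pad\'e approximation.

\section{Introduction}

Let $p$ be a prime and $k\ge0$ an integer. The finite polylogarithm of weight $k$ is the polynomial
$$\fl_{k,p}(z)=\sum_{j=1}^{p-1}\frac{z^j}{j^k}\in\F_p[z].$$
It obeys the same differential equation as the complex polylogarithm:
\begin{equation}\label{ode}
z\frac{d}{dz}\fl_{k,p}(z)=\fl_{k-1,p}(z)\quad(k\ge1),\qquad \fl_{0,p}(z)=\frac{z-z^p}{1-z}.
\end{equation}
For $\alpha\in\Q$, the residues $\fl_{k,p}(\alpha)$ define an element $\fl_k(\alpha)$ of the $\Q$-algebra
$$\cA=\prod_p\F_p\Big/\bigoplus_p\F_p .$$
Thus $\fl_k(\alpha)\ne0$ means that $\fl_{k,p}(\alpha)\neq0$ for infinitely many $p$. We are concerned with the non-vanishing, the irrationality and the linear independence of these elements.

\medskip

The polynomials $\fl_{k,p}$ occur in the work of Kummer and Mirimanoff on Fermat's equation. Their functional equations were studied by M.~Kontsevich and by P.~Elbaz-Vincent and H.~Gangl \cite{EG}, and A.~Besser \cite{Be} related them to $p$-adic polylogarithms. K.~Sakugawa and S.~Seki \cite{SS} considered their values in $\cA$, the ring in which M.~Kaneko and D.~Zagier \cite{KZ} define finite multiple zeta values.

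Many identities are known between such values, but very few of them are known to be non-zero. The difficulty is already visible in weight one. For odd $p$ and $\alpha\neq0,1$ we have
\begin{equation}\label{fermat}
\fl_{1,p}(\alpha)\equiv-\alpha\,q_p(\alpha)-(1-\alpha)\,q_p(1-\alpha),\qquad q_p(x)=\frac{x^{p-1}-1}{p},
\end{equation}
whenever $\alpha$ and $1-\alpha$ are units at $p$. Hence $\fl_1(2)\ne0$ is equivalent to the infinitude of non-Wieferich primes. J.~H.~Silverman \cite{Si} deduced this infinitude, in every base, from the $abc$ conjecture. Irrationality and transcendence in $\cA$ are discussed by F.~Luca and W.~Zudilin \cite{LZ} and by T.~Matsusaka and Seki \cite{MS}.

Unconditional progress is very recent. For odd $k\ge3$, the value $\fl_k(-1)$ is a non-zero rational multiple of the finite zeta value $Z(k)=(B_{p-k}/k)_p$. Matsusaka \cite{Ma} proved that one of $Z(3)$ and $Z(5)$ is non-zero. The preprint \cite{W} announces that there are infinitely many non-Wolstenholme and non-Wieferich primes, that is, $\fl_3(-1)\neq0$ and $\fl_1(2)\ne0$. These results concern a few points of very small height. For a general rational $\alpha$, as far as we know, it had not been excluded that $\fl_k(\alpha)=0$ {\it for all} $k$.

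\medskip

We exclude this at {\it every algebraic point} other than $0$ and $1$. We show that the values span a space of infinite dimension, with a lower bound which is a power of the weight.

\begin{remark}
Let us compare with the complex case. Following K.~Ball and T.~Rivoal \cite{BR}, Rivoal \cite{Ri} and R.~Marcovecchio \cite{Mar} obtained a lower bound of order $\log s$ for the dimension spanned by ${\rm Li}_1(\alpha),\ldots,{\rm Li}_s(\alpha)$, when $0<|\alpha|<1$. S.~Fischler \cite{Fi} raised it to the order $\sqrt{s/\log s}$, and L.~Mistiaen \cite{Mi} treated points outside the disk of convergence. Theorem \ref{dim} is the counterpart of Fischler's theorem in $\cA$. The complex proofs rely on linear forms of small absolute value, which have no meaning in $\cA$.
\end{remark}

\begin{remark}
Our results fall short of the expected ones. For a general $\alpha$, one expects all the $\fl_k(\alpha)$ to be linearly independent. We do not prove the non-vanishing of $\fl_k(\alpha)$ in a prescribed weight. In particular, the problem of non-Wieferich primes in an arbitrary base remains open.
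\end{remark}

The proof studies the matrix of a system of Pad\'e type conditions. From \cite{Fi} we take the idea of differentiating in two variables, one of which shifts the weight, and the estimate for the denominators. Hankel determinants have lately been applied to real zeta values by A.~Fauzan \cite{Fa} and by Fischler, L.~Lai, J.~Sprang and Zudilin \cite{FLSZ}. Exploiting the high divisibility of a determinant by a prime is familiar from the work of D.~R.~Heath-Brown \cite{HB}.

There are three further points. First, the rank of our matrix modulo $p$ is bounded in terms of $p$, however many shifts of the weight are used. This replaces the smallness of linear forms. Second, we use operators which lower the weight as well as operators which raise it. This multiplies the number of conditions, while it enlarges only additively the set of weights to be eliminated, and it yields the exponent $2/3$. Third, the minors of the matrix have unexpectedly small degree in the point, which gives the square root of the height.

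\section{Notation and statement of the results}

Let $K$ be a number field and $\cO_K$ its ring of integers. By a {\it prime} of $K$ we always mean a prime ideal $\fp$ of residue degree one, and we write $p$ for its norm, so that $\cO_K/\fp=\F_p$. For a set $\cP$ of primes of $K$, we put
$$\delta(\cP)=\limsup_{X\to\infty}\frac1X\sum_{\fp\in\cP,\ p\le X}\log p,\qquad
\cA_\cP=\prod_{\fp\in\cP}\F_p\Big/\bigoplus_{\fp\in\cP}\F_p .$$
The number $\delta(\cP)$ is the upper natural density of $\cP$, and it equals $1$ for the set of all primes. When $\cP$ is infinite, $K$ embeds diagonally in $\cA_\cP$.

Fix pairwise distinct $\alpha_1,\ldots,\alpha_m\in K\setminus\{0,1\}$ and non-zero $\gamma_1,\ldots,\gamma_m\in K$. Put
$$h=1+\max_i h(\alpha_i),$$
where $h(\cdot)$ is the absolute logarithmic Weil height. For all but finitely many $\fp$, we define
$$\xi_0(\fp)=1,\qquad \xi_k(\fp)=\sum_{i=1}^m\gamma_i\,\fl_{k,p}(\alpha_i)\in\F_p\quad(k\ge1).$$
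We denote by $\xi_k$ the resulting element of $\cA_\cP$. The basic case is $m=1$ and $\gamma_1=1$, where $\xi_k=\fl_k(\alpha_1)$.

The letters $c$ and $C$ stand for positive constants {\it depending only on $m$ and $[K:\Q]$}.

\begin{theorem}\label{dim}
Let $\delta=\delta(\cP)>0$ and $s\ge4$. Then, in $\cA_\cP$,
$$\dim_K\,(K+K\xi_1+\cdots+K\xi_s)\ \ge\ c\,s\,\sqrt{\frac{\delta}{s\log s+h}}\ .$$
\end{theorem}

\begin{theorem}\label{irr}
Let $\delta=\delta(\cP)>0$ and $s\ge4$. The number $N$ of integers $1\le k\le s$ with $\xi_k\notin K$ satisfies
$$N+1\ \ge\ c\,\min\left\{\Bigl(\frac{\delta s^2}{\log s}\Bigr)^{1/3},\ \frac{\delta s}{\log s},\ s\sqrt{\frac{\delta}{h}}\right\}.$$
\end{theorem}

The first term is the smallest as soon as $s$ is large in terms of $\delta$ and $h$.

\begin{corollary}\label{dens}
$({\rm i})$ Let $s\ge4$ and $y_1,\ldots,y_s\in K$. The primes $\fp$ such that $\xi_k(\fp)\equiv y_k$ for all $1\le k\le s$ have upper density at most
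$$C\Bigl(\frac{\log s}{s}+\frac{h}{s^2}\Bigr).$$
$({\rm ii})$ For large $s$, there are at least $c\,s^{2/3}/(\log s)^{1/3}$ integers $k\le s$ such that $\xi_k(\fp)\ne0$ on a set of primes of positive upper density.
\end{corollary}

Indeed, (i) follows from Theorem \ref{dim} applied to the set in question, on which the dimension is $1$. For (ii), let $I$ be the set of those $k\le s$ which have the stated property. Apply Theorem \ref{irr} to the set of primes at which $\xi_k(\fp)=0$ for all $1\le k\le s$ outside $I$. This set has density $1$.

Multiplying all the $\gamma_i$ by a common denominator, we assume from now on that $\gamma_i\in\cO_K$.

\section{Construction of a system of Pad\'e type conditions}

Fix $s\ge4$. We use two variables $z$ and $x$, and put
$$t=z-1,\qquad \ell=\log(1+t)\in\Q[[t]],\qquad \theta=z\frac{\partial}{\partial z},\qquad \partial=\frac{\partial}{\partial x},\qquad\nabla=\theta-\partial .$$
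We write $[t^e]F$ for the coefficient of $t^e$ in a series $F$. With $\beta_i=\alpha_i/(1-\alpha_i)$, let
\begin{equation}\label{G}
G=\sum_{i=1}^m\gamma_i\frac{\alpha_i(z-1)}{1-\alpha_iz}=\sum_{i=1}^m\gamma_i\frac{\beta_it}{1-\beta_it}.
\end{equation}
This rational function is regular at $z=1$ and has a simple pole at each $1/\alpha_i$.

\begin{notation}
Let $\lambda=(\lambda_0,\ldots,\lambda_s)\in K^{s+1}$.
\begin{itemize}
\item[(i)] For $F\in K[[t]]$, we denote by $\Int(F)$ the series without constant term such that $\theta\,\Int(F)=F$.
\item[(ii)] We put $F_0=\lambda_0G$ and $F_k=\lambda_k+\Int(F_{k-1})$ for $1\le k\le s$.
\item[(iii)] We denote by $\varphi_\lambda$ the $K[[t]]$-linear map, on polynomials of degree at most $s$ in $x$, given by
$$\varphi_\lambda(x^k)=(-1)^kk!\,F_k .$$
\item[(iv)] For $b\ge0$ and such a polynomial $P=P(z,x)$, we put $\sigma_b(P)=(\partial^bP)(z,-\ell)$.
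\end{itemize}
\end{notation}

The following identities are checked on the monomials $x^k$, using $\Int^k(1)=\ell^k/k!$.

\begin{facts}\label{facts}
\begin{itemize}
\item[(i)] $\theta\,\sigma_b(P)=\sigma_b(\nabla P)$.
\item[(ii)] $\theta\,\varphi_\lambda(P)=\varphi_\lambda(\nabla P)+\lambda_0\,(\theta G)\,P(z,0)$.
\item[(iii)] $\varphi_\lambda=\lambda_0\,\varphi_{(1,0,\ldots,0)}+\sum_{k=1}^s(-1)^k\lambda_k\,\sigma_k$.
\end{itemize}
\end{facts}

Put $w=\lfloor s/2\rfloor$. Let $I\subset\{1,\ldots,s\}$ be a set of weights, about which no assumption will be made. Let $u,v$ be integers with
\begin{equation}\label{param}
u\ge1,\qquad v\ge2,\qquad uv\le w,\qquad |I|\,(u+v)\le w/4 .
\end{equation}
We put
$$J=\{b\ge0\ :\ k-v<b<k+u\ \text{ for some }k\in I\},$$
so that $|J|\le w/4$.

\begin{definition}
For $n\ge1$, let $\mathcal V_n$ be the space of $A\in K[z,x]$ with $\deg_zA<n$ and $\deg_xA<w$. We denote by $M_n(\lambda)$ the matrix, in the monomial basis of $\mathcal V_n$, whose rows are the following linear forms:
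\begin{align*}
&\text{first kind:}&&A\longmapsto[t^e]\,\sigma_b(A)&&(b\in J,\ \ 0\le e<2n),\\
&\text{second kind:}&&A\longmapsto[t^e]\,\varphi_\lambda(x^g\partial^jA)&&(0\le j<u,\ \ 0\le g<v,\ \ n\le e<2n).
\end{align*}
We write $r_0$ for the rank of the rows of the first kind, and $r_0+r_1$ for the rank of $M_n(\lambda)$.
\end{definition}

The rows of the second kind vanish at $A$ exactly when there are polynomials $B_{j,g}(z)$ of degree less than $n$ with
\begin{equation}\label{pade}
\varphi_\lambda(x^g\partial^jA)-B_{j,g}=O(t^{2n})\qquad(0\le j<u,\ 0\le g<v).
\end{equation}

Call a prime $\fp$ {\it good} if $p>\max(2n,s+1)$ and all the $\gamma_i$, $\alpha_i$, $1-\alpha_i$ are units at $\fp$. Modulo $t^{2n}$, the operator $\Int$ only involves division by integers less than $2n$. So the construction makes sense over $\F_p$ for good $\fp$, and it commutes with reduction.

\begin{proposition}\label{modp}
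Let $\lambda\in\cO_K^{s+1}$ and let $\fp$ be good. Suppose that, for some $\eta\in\F_p$,
$$\lambda_k\equiv\eta\,\xi_k(\fp)\pmod\fp\qquad\text{for all }k\in\{0,\ldots,s\}\setminus I.$$
Then the rank of $M_n(\lambda)$ modulo $\fp$ is at most $r_0+mup$.
\end{proposition}

\begin{proof}
We work over $\F_p$, and write $\xi=(\xi_0(\fp),\ldots,\xi_s(\fp))$. By Facts \ref{facts} (iii), the map $\varphi_\lambda-\eta\varphi_\xi$ is a linear combination of the $\sigma_k$ with $k\in I$. By the Leibniz rule, $\sigma_k(x^g\partial^jA)$ is a combination of the $\sigma_b(A)$ with $k+j-g\le b\le k+j$, whose coefficients are polynomials in $\ell$. These indices $b$ belong to $J$. Hence, modulo the rows of the first kind, the rows of the second kind are $\eta$ times those attached to $\xi$. The rows of the first kind have rank at most $r_0$ over $\F_p$. It remains to show that the rows of the second kind attached to $\xi$ have rank at most $mup$.

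We have $\alpha_i^p=\alpha_i$ in $\F_p$ and $z^p=1+t^p$. So (\ref{ode}) shows, by induction on $k$, that the series $F_k$ attached to $\xi$ satisfy
$$F_k\equiv\sum_{i=1}^m\gamma_i\,\fl_{k,p}(\alpha_iz)\pmod{t^{2n}}\qquad(0\le k\le s).$$
Let $0\le\mu<n$. Then
$$z^\mu\,\fl_{k,p}(\alpha_iz)=\sum_{y=\mu+1}^{\mu+p-1}\alpha_i^{y-\mu}\,(y-\mu)^{p-1-k}\,z^y .$$
The terms with $y<n$ are polynomials of degree less than $n$. So are the terms with $y\ge p$ modulo $t^p$, since $z^y\equiv z^{y-p}$. None of these terms contributes to the coefficient of $t^e$ for $n\le e<2n$.

Let $Y$ be a new variable and $D=d/dY$. Over $\F_p$ we have
$$(-1)^kk!\,(Y-\mu)^{p-1-k}=D^k(Y-\mu)^{p-1}.$$
Define linear maps $R_i$, with values in the polynomials of $\F_p[Y]$ of degree less than $p$, by
$$R_i(z^\mu x^k)=\alpha_i^{-\mu}D^k(Y-\mu)^{p-1}.$$
They satisfy $R_i(xP)=DR_i(P)$. For $n\le e<2n$, we therefore obtain
$$[t^e]\,\varphi_\xi(x^g\partial^jA)=\sum_{i=1}^m\gamma_i\sum_{y=n}^{p-1}\binom ye\alpha_i^y\,\bigl(D^gR_i(\partial^jA)\bigr)(y).$$
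All these forms factor through the $mu$ polynomials $R_i(\partial^jA)$, each of which lies in a space of dimension $p$.
\end{proof}

\section{Arithmetic estimates and a linear independence criterion}

We now bound the minors of $M_n(\lambda)$. By (\ref{G}), the entries are polynomials in $\beta_1,\ldots,\beta_m$. In the next two lemmas we regard the $\beta_i$ as indeterminates. For $\lambda\in\cO_K^{s+1}\setminus\{0\}$, we denote by $\|\lambda\|\ge1$ the largest modulus of a conjugate of a coordinate. The {\it length} of a polynomial, in a complex embedding, is the sum of the moduli of its coefficients.

\begin{lemma}\label{size}
For large $n$, there is a positive integer $D_n$ with the following property. For every $\lambda\in\cO_K^{s+1}\setminus\{0\}$, the entries of $D_nM_n(\lambda)$ lie in $\cO_K[\beta_1,\ldots,\beta_m]$. In every embedding, their lengths are at most $s^{6n}$ in the rows of the first kind, and at most $s^{6n}\|\lambda\|$ in the rows of the second kind.
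\end{lemma}

\begin{proof}
Let $D_n$ be the least common multiple of all products of at most $s$ distinct integers between $1$ and $2n$. A prime $q>\sqrt{2n}$ divides $D_n$ to an order at most $\min(s,\lfloor 2n/q\rfloor)$. Each smaller prime contributes a factor at most $(2n)^s$. As in \cite[Lemma 2]{Fi}, the prime number theorem gives
$$\log D_n\le\sum_{j=1}^s\ \sum_{q\le2n/j}\log q+o(n)\le 2n(1+\log s)+o(n).$$
Since $\Int(t^a)=\sum_{j>a}(-1)^{j-a-1}t^j/j$, the coefficient $[t^e]\,\Int^k(t^a)$ is a sum of at most $2^e$ terms $\pm1/(j_1\cdots j_k)$ with $j_1<\cdots<j_k\le e$. Moreover $\ell^k=k!\,\Int^k(1)$ and
$$F_k=\lambda_0\,\Int^k(G)+\sum_{j=1}^k\lambda_j\,\Int^{k-j}(1).$$
Finally, $z^\mu$ has length at most $2^n$ as a polynomial in $t$. So $D_n$ clears all denominators. Apart from the factor $\|\lambda\|$, the lengths are at most $D_n8^ne^{o(n)}$, which is at most $s^{6n}$ for large $n$ because $s\ge4$.
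\end{proof}

The obvious bound for the degree of a minor is $2n$ times the number of its rows of the second kind, which may be of order $uvn^2$. In fact the factor $v$ can be removed.

\begin{lemma}\label{degree}
Every minor of $M_n(\lambda)$ has degree at most $12un^2$ in each $\beta_i$.
\end{lemma}

\begin{proof}
Write $\beta=\beta_i$ and $\varepsilon=1/\beta$. Let $\Omega$ be the field generated over $K$ by the other indeterminates. We compute in $\Omega((\varepsilon))[[t]]$, and call a series {\it regular} if it belongs to $\Omega[[\varepsilon,t]]$. The operator $\Int$ preserves regularity. Put
$$H=\frac{\beta t}{1-\beta t},\qquad L=\log(1-\beta t),\qquad y=\log(1+\varepsilon)-\ell .$$
We claim that, for $k\ge1$,
\begin{equation}\label{polar}
(-1)^kk!\,\Int^k(H)=\frac{\varepsilon}{1+\varepsilon}\,k\,y^{k-1}L+\text{a regular series}.
\end{equation}
For $k=1$, partial fractions give $-\Int(H)=(\varepsilon L+\ell)/(1+\varepsilon)$. The induction step follows from the integration by parts
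$$\Int(k\,y^{k-1}L)=-y^kL+\int_0^t\frac{y^k}{t-\varepsilon}\,dt .$$
The last term is regular, because $t-\varepsilon$ divides $y$ in $\Omega[[\varepsilon,t]]$.

By (\ref{polar}), for a polynomial $P$ with coefficients in $K$,
$$\varphi_\lambda(P)=\lambda_0\gamma_i\Bigl(P(z,0)\,H+\frac{\varepsilon}{1+\varepsilon}\,(\partial P)(z,y)\,L\Bigr)+\text{a regular series}.$$
Take $P=x^g\partial^jA$. The expression in brackets is then a linear combination of the $2u+1$ regular series
$$(\partial^jA)(z,0)\quad(0\le j<u),\qquad(\partial^jA)(z,y)\quad(0\le j\le u).$$
The multipliers in this combination are series independent of $A$, whose coefficients of order less than $2n$ in $t$ lie in $\beta^{2n}\Omega[[\varepsilon]]$. Only the first $2n$ coefficients of each of the $2u+1$ series are involved in the matrix. Hence
$$M_n(\lambda)=M'+\beta^{2n}M'',$$
where $M'$ and $M''$ have entries in $\Omega[[\varepsilon]]$, and $M''$ has rank at most $2n(2u+1)\le6un$. Expanding by multilinearity, we see that every minor belongs to $\beta^{12un^2}\Omega[[\varepsilon]]$.
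\end{proof}

These estimates lead to the following criterion.

\begin{proposition}\label{crit}
Let $\delta=\delta(\cP)>0$, and let $I,u,v$ satisfy {\rm(\ref{param})}. Let $d$ be the dimension of the $K$-subspace of $\cA_\cP$ spanned by the $\xi_k$ with $k\in\{0,\ldots,s\}\setminus I$. Suppose that
\begin{equation}\label{rank}
r_1\ge\frac{uvn}{2}-O(1)\qquad\text{whenever }\lambda_0\neq0,
\end{equation}
with an implied constant independent of $n$ and $\lambda$. Then
\begin{equation}\label{main}
\delta\,uv^2\le C\,d^2\,(w\log s+uh).
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\delta v\ge32md$, since otherwise (\ref{main}) follows from $uv\le w$.

Let $X$ tend to infinity along a sequence realizing the upper limit $\delta$, and put $n=\lceil8mdX/v\rceil$. Choose a basis $\omega_1,\ldots,\omega_d$ of our subspace such that
$$\xi_k=\sum_{l=1}^da_{kl}\,\omega_l,\qquad a_{kl}\in\cO_K\qquad(k\notin I).$$
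Fix representatives $\omega_l(\fp)$. These relations then hold modulo all but finitely many $\fp\in\cP$. Let $\cQ$ be the set of good primes $\fp\in\cP$ with $p\le X$ at which they hold, and put
$$\Theta=\frac1{[K:\Q]}\sum_{\fp\in\cQ}\log p .$$
By the prime ideal theorem, the primes with $p\le2n$ contribute at most $(2+o(1))n\le(\delta/2+o(1))X$ to the sum defining $\delta$. Thus, for large $X$,
\begin{equation}\label{Theta}
\Theta\ge\frac{\delta vn}{20\,md\,[K:\Q]} .
\end{equation}

{\it Choice of $\lambda$.} For $\fp\in\cQ$, the vector $\omega(\fp)\in\F_p^d$ is non-zero, since $\xi_0(\fp)=1$. Consider the vectors $\nu\in\cO_K^d$ which are congruent, modulo each $\fp\in\cQ$, to a multiple $\eta_\fp\,\omega(\fp)$. They form a subgroup of index $\prod_{\fp\in\cQ}p^{d-1}$. By Minkowski's theorem, it contains a vector $\nu\ne0$ with
$$\log\|\nu\|\le(1-1/d)\,\Theta+O(1).$$
Put $\lambda_k=\sum_la_{kl}\nu_l$ for $k\notin I$, and $\lambda_k=0$ for $k\in I$. Then $\lambda$ satisfies the hypothesis of Proposition \ref{modp} at each $\fp\in\cQ$, and $\lambda_0\equiv\eta_\fp\pmod\fp$.

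If $\lambda_0$ were zero, every $\fp\in\cQ$ would divide all the coordinates of $\nu$. Taking the norm of a non-zero coordinate would give $\log\|\nu\|\ge\Theta$, which is false for large $X$. Hence $\lambda_0\neq0$, and (\ref{rank}) applies.

{\it The product formula.} Choose a non-zero minor $\Delta$ of $D_nM_n(\lambda)$ with $r_0$ rows of the first kind and $r_1$ rows of the second kind. Its order is at most $wn$. By Proposition \ref{modp},
$$\ord_\fp\Delta\ge r_1-muX\qquad(\fp\in\cQ).$$
By Lemmas \ref{size} and \ref{degree}, $\Delta$ is the value at $(\beta_1,\ldots,\beta_m)$ of a polynomial over $\cO_K$ with partial degrees at most $12un^2$. Its length is at most $(wn)!\,s^{6wn^2}\|\lambda\|^{r_1}$ in every embedding. Since $h(\beta_i)\le h(\alpha_i)+\log2\le h$, the product formula gives
$$(r_1-muX)\,\Theta\le r_1(1-1/d)\,\Theta+6wn^2\log s+12mun^2h+o(n^2).$$
Now $muX\le uvn/(8d)$, so (\ref{rank}) gives $r_1/d-muX\ge uvn/(4d)$ for large $X$. Therefore
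$$\frac{uvn}{4d}\,\Theta\le 6wn^2\log s+12mun^2h+o(n^2).$$
We insert (\ref{Theta}), divide by $n^2$ and let $X$ tend to infinity.
\end{proof}

It remains to establish (\ref{rank}). The vector $\lambda$ varies with $n$, and all that we know about it is that $\lambda_0\ne0$. So the estimate has to be uniform in $\lambda$.

\section{Non-vanishing of a minor and the end of the proof}

\begin{proposition}\label{nonvan}
Under the conditions {\rm(\ref{param})}, the inequality {\rm(\ref{rank})} holds.
\end{proposition}

We first bound the number of solutions of a general Pad\'e problem in terms of the stable subspaces of a differential system. We then examine these subspaces for our system. The first step is a variant of Shidlovskii's lemma \cite[Chapter 3]{Sh}, in the spirit of \cite{BB} and \cite{FR}. We prove it in the form we need.

Consider an operator $\nabla=\theta+\Gamma$ on $K(z)^N$, where $\Gamma$ is a matrix of rational functions regular at $z=1$. We call a $K(z)$-subspace $U$ {\it stable} if $\nabla U\subset U$. In this case, the module $(K((t))U)\cap K[[t]]^N$ is free and is preserved by $\nabla$. By the formal Cauchy theorem, it has a basis of {\it horizontal} vectors, that is, of vectors killed by $\nabla$.

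\begin{lemma}\label{zero}
Let $E:K[[t]]^N\to K[[t]]^{N'}$ be a $K[[t]]$-linear map such that $E\circ\nabla=(\theta+\Gamma')\circ E$ for a constant matrix $\Gamma'$. Let $\kappa,n\ge1$. Denote by $\Lambda_n$ the space of $P\in K[z]^N$ of degree less than $n$ with $E(P)=O(t^\kappa)$. Then there is a stable subspace $U$ such that
$$\dim_K\Lambda_n\le n\dim U-\kappa\,\rho(U)+O(1).$$
Here $\rho(U)$ is the rank over $K((t))$ of $E$ on $K((t))U$, and the implied constant depends only on $\Gamma$.
\end{lemma}

\begin{proof}
The vectors $P\in K[z]^N$ with $E(P)=O(t^\kappa)$ form a $K[z]$-module $\Lambda$ of rank $N$. Take a reduced basis $P_1,\ldots,P_N$ of $\Lambda$, with degrees $e_1\le\cdots\le e_N$. This means that $\deg\sum b_iP_i=\max_i(\deg b_i+e_i)$ for all polynomials $b_i$. In particular,
$$\dim\Lambda_n=\sum_i\max(n-e_i,0).$$
If $e_1\ge n$, we take $U=0$. Otherwise, let $j_0$ be the last index with $e_{j_0}<n$.

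Let $q(z)$ be a common denominator of $\Gamma$. The operator $tq\nabla$ maps $\Lambda$ to itself, and raises degrees by at most a constant $c_0$ depending only on $\Gamma$. Let $j\ge j_0$ be the first index such that $j=N$ or $e_{j+1}>e_j+c_0$. For $i\le j$, the vector $tq\nabla P_i$ has degree at most $e_j+c_0$, so it is a combination of $P_1,\ldots,P_j$. Thus these vectors span a stable subspace $U$. Since $e_j<n+Nc_0$, we have
$$\dim\Lambda_n\le jn-(e_1+\cdots+e_j)+N^2c_0 .$$

Let $Y_1,\ldots,Y_j$ be a horizontal basis attached to $U$ as above. Then $E(Y_i)=\exp(-\ell\,\Gamma')\,\eta_i$ with constant vectors $\eta_i$. After a constant change of basis, $\eta_1,\ldots,\eta_\rho$ are linearly independent and the others are zero, where $\rho=\rho(U)$. If $\sum b_iY_i$ belongs to $\Lambda$, then $b_1,\ldots,b_\rho$ are divisible by $t^\kappa$. Hence the non-zero polynomial vector $P_1\wedge\cdots\wedge P_j$ is divisible by $t^{\kappa\rho}$. Its degree is at most $e_1+\cdots+e_j$, so this sum is at least $\kappa\rho$.
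\end{proof}

\begin{lemma}\label{const}
If $\Gamma$ is constant and nilpotent, every stable subspace has the form $K(z)U_0$, where $U_0\subset K^N$ and $\Gamma U_0\subset U_0$.
\end{lemma}

\begin{proof}
The horizontal vectors are the $\exp(-\ell\,\Gamma)\eta$ with $\eta\in K^N$, and their coordinates belong to $K[\ell]$. So the ratios of the Pl\"ucker coordinates of a stable subspace lie in $K(z)\cap K(\ell)$. This field is $K$, because $\ell$ is transcendental over $K(z)$. The subspace thus has a constant basis, on which $\nabla$ acts as $\Gamma$.
\end{proof}

We now describe our system. Let $T=K^{uv}$, with basis $\epsilon_{j,g}$ $(0\le j<u,\ 0\le g<v)$. We put $\epsilon_{j,g}=0$ for all other indices. Define linear maps $S$ and $R$ by
$$S\epsilon_{j,g}=(g+1)\,\epsilon_{j,g+1},\qquad R(A)=\sum_{j<u}(\partial^jA)(z,0)\,\epsilon_{j,0}.$$
Write $V_a$ for the space of polynomials in $K[x]$ of degree less than $a$. We extend $\nabla$ to $K(z)V_w\oplus K(z)T$ by
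$$\nabla(A,B)=\bigl(\nabla A,\ \theta B+SB-(\theta G)\,R(A)\bigr).$$
This operator is regular at $z=1$, and it depends neither on $n$ nor on $\lambda$.

\begin{lemma}\label{stable}
Let $U$ be a stable subspace of $K(z)V_w\oplus K(z)T$. Its projection to the first summand is $K(z)V_a$ for some $0\le a\le w$, and
$$\dim\bigl(U\cap K(z)T\bigr)\ge\min(a,u)\,(v-1).$$
\end{lemma}

\begin{proof}
The subspaces of $V_w$ preserved by $\partial$ are the $V_a$. So Lemma \ref{const} gives the first assertion. It also gives $U\cap K(z)T=K(z)T_0$ with $T_0\subset T$ and $ST_0\subset T_0$.

Modulo $K(z)T_0$, the space $U$ is the graph of an element $\Psi$ of $K(z)\otimes{\rm Hom}(V_a,T/T_0)$. We view $R$ as a constant element of the same space, and put $\mathcal N\Psi=S\Psi+\Psi\partial$. Applying $\nabla$ to $(A,\Psi A)$ for $A\in V_a$, we find that the stability of $U$ implies
$$\theta\Psi+\mathcal N\Psi=(\theta G)\,R .$$
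Therefore $\Psi_1=\Psi-GR$ satisfies
$$\theta\Psi_1+\mathcal N\Psi_1=-G\,\mathcal NR .$$
The right-hand side has at most a simple pole at $z=1/\alpha_1$. If $\Psi_1$ had a pole there, the left-hand side would have a pole of order at least two. So the left-hand side is regular at this point. Since $G$ is not, we get $\mathcal NR=0$.

Evaluating $\mathcal NR$ at $x^j/j!$, we obtain
$$\epsilon_{j,1}+\epsilon_{j-1,0}\in T_0\qquad(0\le j<\min(a,u)).$$
Applying $S^{g-1}/(g-1)!$ gives $g\,\epsilon_{j,g}+\epsilon_{j-1,g-1}\in T_0$ for $1\le g<v$. These $\min(a,u)(v-1)$ vectors are triangular with respect to $j$, hence linearly independent.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonvan}]
Dividing $\lambda$ by $\lambda_0$, we may assume that $\lambda_0=1$. Let $E$ be the map whose components are the $\sigma_b(A)$ for $b\in J$, and
$$E_{j,g}(A,B)=\varphi_\lambda(x^g\partial^jA)-B_{j,g}\qquad(0\le j<u,\ 0\le g<v).$$
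We have $\nabla(x^gP)=x^g\nabla P-gx^{g-1}P$, and $\nabla$ commutes with $\partial$. So Facts \ref{facts} (ii) gives
$$E_{j,g}\circ\nabla=\theta E_{j,g}+gE_{j,g-1}.$$
Together with Facts \ref{facts} (i), this shows that Lemma \ref{zero} applies. We take $\kappa=2n$. By (\ref{pade}), the space $\Lambda_n$ is isomorphic to the kernel of $M_n(\lambda)$.

Put
$$J_a=\{b\in J: b<a\},\qquad\chi=\max_{0\le a\le w}(a-2|J_a|).$$
Taking $a=w$ and using (\ref{param}), we get $\chi\ge w/2\ge uv/2$.

Let $U$ be the subspace given by Lemma \ref{zero}. Let $a$ be as in Lemma \ref{stable}, and put $\tau=\dim(U\cap K(z)T)$. On $U\cap K(z)T$, the forms $\sigma_b$ vanish and the $E_{j,g}$ have rank $\tau$. On the quotient $K(z)V_a$, the forms $\sigma_b$ with $b\in J_a$ are independent. Hence $\rho(U)\ge|J_a|+\tau$, while $\dim U=a+\tau$. Consequently
$$\dim\ker M_n(\lambda)\le n\,(a-2|J_a|-\tau)+O(1).$$
If $a\ge u$, then $\tau\ge u(v-1)\ge uv/2$. If $a<u$, then $\tau\ge a$, so that $a-2|J_a|-\tau\le0$. In both cases,
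$$\dim\ker M_n(\lambda)\le n\,(\chi-uv/2)+O(1).$$

On the other hand, the rows of the first kind impose at most $2n|J_a|$ conditions on the elements of $\mathcal V_n$ with $\deg_xA<a$. Their common kernel thus has dimension at least $n\chi$. The number $r_1$ is the difference between the dimensions of the two kernels, which proves (\ref{rank}).
\end{proof}

By Propositions \ref{crit} and \ref{nonvan}, the inequality (\ref{main}) holds for all $I,u,v$ satisfying (\ref{param}). The two theorems follow from two choices of these parameters.

\begin{proof}[Proof of Theorem \ref{dim}]
Take $I=\emptyset$, $u=1$ and $v=w$. Then (\ref{main}) reads $\delta w^2\le Cd^2(w\log s+h)$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{irr}]
Let $I$ be the set of $k\le s$ with $\xi_k\notin K$, so that $|I|=N$ and $d=1$. Put
$$v=\Bigl\lfloor\frac{w}{8(N+1)}\Bigr\rfloor .$$
If $v<2$, then $N+1>w/16$ and we are done. Otherwise, put $u=\min(v,\lfloor w/v\rfloor)$. The conditions (\ref{param}) hold, and (\ref{main}) gives
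$$\delta v^2\le2Ch\qquad\text{or}\qquad\delta uv^2\le2Cw\log s .$$
We have either $u=v$ or $u\ge w/(2v)$. Therefore
$$v\le\max\left\{\Bigl(\frac{2Cw\log s}{\delta}\Bigr)^{1/3},\ \frac{4C\log s}{\delta},\ \sqrt{\frac{2Ch}{\delta}}\right\}.$$
We conclude from $N+1\ge w/(16v)$.
\end{proof}

\section{Examples}

\begin{example}
Take $K=\Q$, $m=1$ and $\alpha_1=a$, an integer at least $2$. By Corollary \ref{dens} (i), for each $\varepsilon>0$ there is a constant $C_\varepsilon$, independent of $a$, with the following property. For all primes $p$ outside a set of upper density at most $\varepsilon$, there is an integer $1\le k\le C_\varepsilon\sqrt{\log a}$ such that
$$\sum_{j=1}^{p-1}\frac{a^j}{j^k}\not\equiv0\pmod p .$$
In view of (\ref{fermat}), this is a statement of non-Wieferich type, valid in every base, in which weight one is replaced by a short range of weights. The same holds for $a\in\Q\setminus\{0,1\}$, with $1+h(a)$ in place of $\log a$.
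\end{example}

\begin{example}
Let $\alpha\ne0,\pm1$. The substitution $j\mapsto p-j$ gives $\alpha\,\fl_k(1/\alpha)=(-1)^k\fl_k(\alpha)$. With $(\alpha_1,\alpha_2)=(\alpha,1/\alpha)$ and $(\gamma_1,\gamma_2)=(1,\pm\alpha)$, we get
$$\xi_k=\bigl(1\pm(-1)^k\bigr)\,\fl_k(\alpha).$$
So our bounds hold for the even weights and for the odd weights separately.

For $K=\Q(i)$ and $\alpha=i$, the primes concerned lie above the $p\equiv1\pmod4$. Let $E_n$ denote the Euler numbers. The formula for alternating sums of powers in terms of Euler polynomials gives, for even $k$ with $2\le k<p-1$,
$$2\,\fl_{k,p}(i)\equiv(1+i)\,E_{p-1-k}.$$
Hence, for large $s$, the elements $(E_{p-k}\bmod p)_p$ of $\cA$, with $k$ odd and $3\le k\le s$, span a $\Q$-vector space of dimension $\gg\sqrt{s/\log s}$. For $\gg s^{2/3}/(\log s)^{1/3}$ of these $k$, the primes not dividing $E_{p-k}$ have positive upper density.
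\end{example}

\begin{example}
Let $(f_j)$ be the Fibonacci sequence. Take $K=\Q(\sqrt5)$, $\alpha_{1,2}=(1\pm\sqrt5)/2$ and $\gamma_{1,2}=\pm1/\sqrt5$. For large $s$, there are $\gg s^{2/3}/(\log s)^{1/3}$ weights $k\le s$ for which no rational number $y$ satisfies
$$\sum_{j=1}^{p-1}\frac{f_j}{j^k}\equiv y\pmod p$$
for all large primes $p\equiv\pm1\pmod5$.
\end{example}

\end{document}
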